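\documentclass[12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\def\C{{\mathbb C}} \def\D{{\mathbb D}} \def\R{{\mathbb R}}
\def\T{{\mathbb T}} \def\Z{{\mathbb Z}}
\def\bfa{{\bf a}} \def\bfb{{\bf b}} \def\bfe{{\bf e}} \def\bfi{{\bf i}}
\def\cc{{\curvearrowright}}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\epsilon}
\newcommand{\im}{\mathrm{i}}
\newcommand{\Ca}{\mathbf{Cantor}}
\newcommand{\SW}{\mathcal{SW}}
\newcommand{\FSW}{\mathcal{FSW}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Factor}{\operatorname{Factor}}
\newcommand{\dist}{\operatorname{dist}}

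\begin{document}
\title{The simplex of stable weak equivalence classes\\ of a nonamenable group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bowen and Tucker-Drob proved that the stable weak equivalence classes of measure-preserving actions of a countable group $\Ga$ form a Choquet simplex. The face of essentially free classes is a point when $\Ga$ is amenable, and they showed that it has uncountably many extreme points when $\Ga$ contains a nonabelian free group. We prove that it has continuum many extreme points whenever $\Ga$ is nonamenable. In fact every nonamenable group has a continuum of pairwise weakly inequivalent actions which are essentially free, mixing and strongly ergodic, and which all have the Koopman representation of a Bernoulli shift. We also show that the face of free classes can be neither a Bauer simplex nor the Poulsen simplex. These results answer questions recorded by Bowen and by Burton and Kechris.
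\end{abstract}

\noindent
{\bf Keywords}: weak containment, algebraic actions, expander codes\\
{\bf MSC}: 37A15, 37A35

\tableofcontents

\section{Introduction}

Let $\bfa=\Ga\cc(X,\mu)$ and $\bfb=\Ga\cc(Y,\nu)$ be probability measure-preserving (pmp) actions of a countable group. Following Kechris \cite{Ke10}, one calls $\bfa$ {\bf weakly contained} in $\bfb$, written $\bfa\prec\bfb$, if the finite statistics of $\bfa$ can be imitated in $\bfb$. This means that, given a finite measurable partition $\{P_i\}$ of $X$, a finite $F\subseteq\Ga$ and $\eps>0$, some measurable partition $\{Q_i\}$ of $Y$ satisfies
$$|\mu(gP_i\cap P_j)-\nu(gQ_i\cap Q_j)|<\eps\qquad\text{for all }g\in F\text{ and all }i,j.$$
One calls $\bfa$ {\bf stably weakly contained} in $\bfb$, written $\bfa\prec_s\bfb$, if $\bfa\times\bfi\prec\bfb\times\bfi$, where $\bfi$ is the trivial action on $[0,1]$. The equivalence relations attached to these two preorders are {\bf weak equivalence} and {\bf stable weak equivalence}.

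Bowen and Tucker-Drob \cite{BTD} proved that the space $\SW_\Ga$ of stable weak equivalence classes is a Choquet simplex whose extreme points are the classes of ergodic actions, and they asked which simplex it is. The essentially free classes form a closed face $\FSW_\Ga$. For amenable $\Ga$ this face is a single point. If $\Ga$ contains the free group $F_2$, then by \cite[Theorem 12.3]{BTD} it has a continuum of extreme points represented by mixing, strongly ergodic actions.

What happens for the remaining nonamenable groups? Bowen \cite{Bo15} lists as open the problem of finding even two weakly inequivalent ergodic actions of an arbitrary nonamenable group. Burton and Kechris \cite[Section 3.4]{BK} ask whether there is a nonamenable group all of whose strongly ergodic actions are weakly equivalent to a Bernoulli shift.

Our main result, Theorem \ref{thm:main}, settles both questions by removing the hypothesis of a free subgroup. {\em Every countable nonamenable group has essentially free, mixing, strongly ergodic actions $\bfa_p$, $2\le p\le4$, such that}
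$$\bfa_r\prec_s\bfa_p\iff\bfa_r\prec\bfa_p\iff r\le p.$$
So there is a dichotomy for all countable groups: either $\Ga$ is amenable and $\FSW_\Ga$ is a point, or $\FSW_\Ga$ has continuum many extreme points (Corollary \ref{cor:dichotomy}). The second case includes the free Burnside groups of large odd exponent and all infinite torsion groups with property (T).

The actions in \cite{BTD} are Gaussian, and they are told apart by their Koopman representations. Ours all have the Koopman representation of a Bernoulli shift. The action $\bfa_p$ is the Pontryagin dual of a countable $\Ga$-invariant subgroup of $\ell^p(\Ga)$, and we distinguish these actions by means of linear equations. Given $p<r$, we write down a finite system of equations over $\Z\Ga$ which has a nonzero solution in $\ell^r(\Ga)$ (Section \ref{sec:solutions}). This yields a nonconstant torus-valued solution on the probability space of $\bfa_r$. If $\bfa_r\prec\bfa_p$, then the space of $\bfa_p$ carries an approximate solution $f$ which is far from constant. But the system is an error-correcting code, and its decoding map has two properties: it keeps functions near $f$ close to $f$, and it halves the $\ell^p$-norm of the gradient. Iterating the decoding map shows that $f$ is nearly constant (Section \ref{sec:poincare}).

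Knowing that $\FSW_\Ga$ is large, one can ask about its shape. It is a Bauer simplex if $\Ga$ has property (T) \cite[Theorem 11.1]{BTD}, and it is the Poulsen simplex if $\Ga$ is a nonabelian free group \cite[Corollary 1.1]{Bu}. Burton and Kechris \cite[Problem 10.32]{BK} ask whether it is the Poulsen simplex whenever $\Ga$ fails to have property (T). Theorem \ref{thm:products} gives nonamenable counterexamples. For instance, when $\Ga=SL_3(\Z)\times F_2$ the simplex is neither Bauer nor Poulsen.

\subsection{Related literature}

The survey \cite{BK} is a general reference for weak containment. Every nonamenable group was already known to have continuum many classes of free {\em non-ergodic} actions \cite[Remark 4.3]{TD}. Uncountable families of free ergodic classes were first found by Ab\'ert and Elek \cite{AE}, using profinite actions of certain residually finite groups. The family in \cite{BTD} rests on Okayasu's theorem about $\ell^p$-representations of free groups \cite{Ok}, and it suggested the use of the $\ell^p$ scale here. Gerasimova and Monod \cite{GM} construct many exotic group $C^*$-algebras for some groups without free subgroups. Our method does not address that problem.

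Hayes \cite{Ha} proved that an algebraic action with a dense group of square summable homoclinic points is weakly contained in a Bernoulli shift. Our examples show that the exponent $2$ is optimal for every nonamenable group (Remark \ref{rem:hayes}). Austin, Bowen and Shriver \cite{ABS} used low-density parity-check codes to build algebraic actions of particular groups which are very different from Bernoulli shifts.

Our equations form a Tanner code \cite{Tan} with alphabet the circle. Iterated local decoding on an expander is the idea of Sipser and Spielman \cite{SS}, and expander codes over the reals were studied by Guruswami, Lee and Razborov \cite{GLR}. Nonamenability has been combined with generic matrix coefficients before, by Bartholdi \cite{Ba} for cellular automata and in OpenAI's solution of Dixmier's problem \cite{OAI}. The latter assigns the edges of a Cayley graph of large degree to their endpoints so that each vertex receives few edges, and labels them by random vectors whose small subfamilies are well behaved. Section \ref{sec:solutions} uses the same combination.

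Two ingredients are known, and we prove them in the form we need. Theorem \ref{thm:ramanujan} is a case of the operator amplification of Jeronimo, Mittal, Roy and Wigderson \cite{JMRW}, which builds on work of Ben-Aroya and Ta-Shma \cite{BT,Ta}. Part (1) of Theorem \ref{thm:code} is an interpolation property from compressed sensing \cite{CT,CRT}.

\section{Preliminaries}

\subsection{Glossary}

\begin{itemize}
\item A pmp action is {\bf strongly ergodic} if $\mu(Y_j)(1-\mu(Y_j))\to0$ whenever $\mu(gY_j\vartriangle Y_j)\to0$ for all $g\in\Ga$.
\item A metrizable Choquet simplex is {\bf Bauer} if its extreme points form a closed set. It is {\bf Poulsen} if it has more than one point and its extreme points are dense.
\end{itemize}

\subsection{Notation}

All groups are countable and all probability spaces are standard. As in \cite{BTD}, $\Factor(\bfa)$ is the set of invariant measures on $\Ca^\Ga$ which are factors of $\bfa$, and $SW(\bfa)$ is the weak* closure of $\Factor(\bfa\times\bfi)$. The space $\SW_\Ga$ consists of the sets $SW(\bfa)$, with the Vietoris topology and with convex combinations taken elementwise. By \cite[Theorem 10.1 and Lemma 10.2]{BTD} it is a simplex, its extreme points are the sets $SW(\bfa)$ with $\bfa$ ergodic, and the representing measure of $SW(\bfa)$ is the distribution of the classes of the ergodic components of $\bfa$. The law of the stabilizer is a continuous affine function on $\SW_\Ga$ (see \cite[Section 1]{BTD}), so $\FSW_\Ga$ is a closed face.

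We write $\T=\R/\Z$, $\bfe(t)=\exp(2\pi\im t)$, and $\D$ for the closed unit disk in $\C$. The Euclidean norm of a real vector is $|\xi|$, and $\dist$ is the induced metric on $\T^k$. On $\C^n$ we use the {\em normalized} norms
$$\|z\|_q=\Big(\frac1n\sum_{i=1}^n|z_i|^q\Big)^{1/q},$$
which increase with $q$. For a measure space $\Omega$ and $f:\Omega\to\C^n$ we put
$$\|f\|_{p,q}=\Big(\int_\Omega\|f(\omega)\|_q^p\,d\omega\Big)^{1/p}.$$

If $\Ga$ acts on $\Omega$, then it acts on functions by $(gf)(\omega)=f(g^{-1}\omega)$. The left regular representation is denoted $\lambda$. Let $S=(s_1,\dots,s_n)\in\Ga^n$, with repetitions allowed. For a scalar function $h$ and a $\C^n$-valued function $f$ define
$$P_Sh=\frac1n\sum_{i=1}^ns_ih,\qquad\sigma_Sf=(s_1f_1,\dots,s_nf_n).$$
If the action preserves the measure then $\sigma_S$ is an isometry for each norm $\|\cdot\|_{q,q}$. Let $\rho(S)$ be the norm of $P_S$ on $\ell^2(\Ga)$. By Kesten's theorem, $\Ga$ is nonamenable if and only if $\rho(S)<1$ for some $S$.

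\section{Algebraic actions}

\begin{defn}
Let $1\le p<\infty$. An {\bf $\ell^p$-module} is a countable $\Ga$-invariant additive subgroup $M$ of $\ell^p(\Ga;\R)$. Let $X_M=\operatorname{Hom}(M,\T)$ be the dual of the discrete group $M$, with Haar probability measure $\mu$. We denote by $\bfa(M)$ the action $\Ga\cc(X_M,\mu)$ given by $(gx)(m)=x(g^{-1}m)$.
\end{defn}

For example, if $\Z\Ga$ is the group of finitely supported integer-valued functions, then $\bfa(\Z\Ga)$ is the Bernoulli shift on $\T^\Ga$. In general the characters $\chi_m(x)=\bfe(x(m))$ form an orthonormal basis of $L^2(X_M)$, and $g\chi_m=\chi_{gm}$. We write $\widehat f(m)=\int f\overline{\chi_m}\,d\mu$.

\begin{prop}\label{prop:koopman}
Let $\Ga$ be nonamenable and let $M$ be an $\ell^p$-module. Then the Koopman representation on $L^2_0(X_M)$ embeds in $\lambda^{\oplus\infty}$, and $\bfa(M)$ is mixing and strongly ergodic. If $\Z\Ga\subseteq M$, then $\bfa(M)$ is essentially free and this representation is isomorphic to $\lambda^{\oplus\infty}$.
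\end{prop}

\begin{proof}
The representation is the permutation representation on $\ell^2(M\setminus\{0\})$. The stabilizer of a nonzero $m$ preserves the finite set on which $|m|$ is largest, so it is finite. Hence each orbit contributes a subrepresentation of $\lambda$. This implies mixing. Since $\Ga$ is nonamenable it also rules out almost invariant vectors in $L^2_0(X_M)$, so the action is strongly ergodic.

If $\Z\Ga\subseteq M$, then restriction is a factor map onto $\bfa(\Z\Ga)$, so $\bfa(M)$ is essentially free. Moreover $M\setminus\{0\}$ then contains infinitely many free orbits, so the representation contains $\lambda^{\oplus\infty}$. Two unitary representations which embed in each other are isomorphic.
\end{proof}

The exponent $p$ enters through a gradient. For $v\in\Ga$ and $t\in\R$ define $y_{v,t}\in X_M$ by $y_{v,t}(m)=t\,m(v)+\Z$. Call $f:X_M\to\C^n$ a {\bf cylinder function} if
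$$f(x)=F(x(m_1),\dots,x(m_l))$$
for some $m_1,\dots,m_l\in M$ and some Lipschitz $F:\T^l\to\C^n$. Its {\bf gradient} is
$$\nabla f(x,v)=\frac{d}{dt}\Big|_{t=0}f(x+y_{v,t}).$$
We give $X_M\times\Ga$ the product of $\mu$ with counting measure, and the diagonal action of $\Ga$. The map $(x,v)\mapsto(v^{-1}x,v)$ conjugates this action to the action on the second coordinate alone. So $P_S$ has norm $\rho(S)$ on $L^2(X_M\times\Ga)$.

\begin{lem}\label{lem:gradient}
Let $M$ be an $\ell^p$-module, $f:X_M\to\C^n$ a cylinder function and $q\ge1$.
\begin{enumerate}
\item[(1)] $\nabla f$ exists almost everywhere and $\|\nabla f\|_{p,q}<\infty$.
\item[(2)] For $S\in\Ga^n$, $\sigma_Sf$ is a cylinder function and $\nabla\sigma_Sf=\sigma_S\nabla f$.
\item[(3)] $2\pi|m(v)|\,\|\widehat f(m)\|_q\le\|\nabla f\|_{p,q}$ for all $m\in M$ and $v\in\Ga$.
\end{enumerate}
\end{lem}

\begin{proof}
For all $x$ and $v$, the function $t\mapsto f(x+y_{v,t})$ is Lipschitz with constant at most $C\sum_j|m_j(v)|$, where $C$ depends only on $F$. So it is differentiable at almost every $t$. By Fubini's theorem and the translation invariance of $\mu$, it is differentiable at $0$ for almost every $x$. Since each $m_j$ lies in $\ell^p(\Ga)$, the same bound gives (1). Part (2) follows from the identity $g^{-1}y_{v,t}=y_{g^{-1}v,t}$. Finally, dominated convergence lets us differentiate $\int f(x+y_{v,t})\overline{\chi_m(x)}\,d\mu(x)=\bfe(t\,m(v))\widehat f(m)$ at $t=0$. We get
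$$\int\nabla f(x,v)\overline{\chi_m(x)}\,d\mu(x)=2\pi\im\,m(v)\widehat f(m),$$
which implies (3).
\end{proof}

\section{Almost Ramanujan tuples}

If $s_1,\dots,s_n$ freely generate a free group then $\rho(S)$ has order $n^{-1/2}$. The following theorem is our substitute for a free subgroup. The proof is the wide replacement product argument of \cite{BT,Ta,JMRW}, shortened because we do not need an explicit construction.

\begin{thm}\label{thm:ramanujan}
Let $\Ga$ be nonamenable and $\eps>0$. There are arbitrarily large $n$ for which some $S\in\Ga^n$ satisfies $\rho(S)\le n^{-1/2+\eps}$.
\end{thm}

\begin{proof}
Replacing a tuple by the list of all products of $j$ of its entries replaces its averaging operator by the $j$-th power. So there is a tuple $T_0$, of length $l_0$ say, with $\rho(T_0)\le1/2$. Fix an integer $w\ge2$ with
\begin{equation}\label{eqn:w}
\frac{w-1}{2w+\log_2l_0}>\frac12-\eps.
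\end{equation}
For $j\ge1$ let $T$ be the list of products of $j$ entries of $T_0$. It has length $l=l_0^j$, and $\rho(T)\le\delta:=2^{-j}$. Index it as $T=(t_c)_{c\in\Z/l\Z}$ and let $V=(\Z/l\Z)^w$.

Let $D=\lfloor8\delta^{-2}\log(4|V|)\rfloor+1$ and choose $z_1,\dots,z_D\in V$ independently and uniformly. For a nontrivial character $\chi$ of $V$, Hoeffding's inequality bounds the probability that $|D^{-1}\sum_a\chi(z_a)|>\delta$ by $4\exp(-D\delta^2/8)<1/|V|$. Fix a choice for which this happens for no nontrivial $\chi$. On $\ell^2(V;\ell^2(\Ga))$ define
$$HF(v)=\frac1D\sum_{a=1}^DF(v+z_a),\qquad JF(v)=\frac1{|V|}\sum_{z\in V}F(v+z),\qquad U_iF(v)=\lambda(t_{v_i})F(v),$$
where $1\le i\le w$. Each $U_i$ is unitary, $J$ is the orthogonal projection onto the constant functions, and $E:=H-J$ has norm at most $\delta$.

If $i\le i'$ and each of $H_i,\dots,H_{i'-1}$ is a translation by an element of $V$, then
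$$JU_iH_iU_{i+1}\cdots H_{i'-1}U_{i'}J=P_T^{\,i'-i+1}J.$$
This is because the coordinates $v_i,\dots,v_{i'}$ of a uniform $v\in V$ remain independent and uniform after adding constants to them. By averaging, the identity also holds when each of $H_i,\dots,H_{i'-1}$ is $H$ or $J$. So $JU_iEU_{i+1}\cdots EU_{i'}J$ equals $P_TJ$ if $i=i'$, and vanishes if $i<i'$. In either case its norm is at most $\delta^{i'-i+1}$.

Let $W=U_1HU_2H\cdots U_wH$ and expand each $H$ as $J+E$. The term with no $J$ has norm at most $\delta^w$. In any other term, let the first $J$ be in position $i$ and the last in position $i'$. Applying the previous paragraph between consecutive occurrences of $J$, we see that the term has norm at most $\delta^{i-1}\delta^{i'-i}\delta^{w-i'}=\delta^{w-1}$. Hence $\|W\|\le2^w\delta^{w-1}$.

Writing out the averages shows that $JW^wJ=P_SJ$ for a tuple $S$ indexed by a starting point in $V$ and a sequence of $w^2$ elements of $\{1,\dots,D\}$. Its length is $n=l^wD^{w^2}$, and $\rho(S)\le\|W\|^w$. As $j\to\infty$,
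$$\log_2n=jw(2w+\log_2l_0)+O(\log j),\qquad-\log_2\rho(S)\ge jw(w-1)-w^2.$$
By \eqref{eqn:w}, the tuple $S$ is as required for all large $j$.
\end{proof}

\section{Local codes}

Here we choose the coefficients of our equations. No group is involved yet. Given integer $n\times k$ matrices $A$ and $B$, let $\ga_1,\dots,\ga_n$ be the rows of $A$ and $\ga_{n+1},\dots,\ga_{2n}$ the rows of $B$. Define $\alpha,\beta:\T^k\to\D^n$ by
$$\alpha(u)=\bfe(Au),\qquad\beta(u)=\bfe(Bu),$$
where $\bfe$ is applied to each coordinate. We will prove:

\begin{thm}\label{thm:code}
Let $2<q<4$. There are constants $N\ge1$ and $0<c\le1$, depending only on $q$, such that the following holds for all large $n$. Put $k=\lfloor n^{2/q}\rfloor$ and $d=\lfloor k/\log^2n\rfloor$. Then there are integer $n\times k$ matrices $A,B$, with $A$ of rank $k$, and a map $\Phi:\D^n\to\D^n$ with these properties.
\begin{enumerate}
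\item[(1)] For every $I\subseteq\{1,\dots,2n\}$ with $|I|\le d$ and every $b\in\R^I$ there is $\xi\in\R^k$ with
$$\langle\ga_j,\xi\rangle=b_j\quad(j\in I),\qquad|\langle\ga_j,\xi\rangle|\le\frac{2N|b|}{\sqrt d}\quad(j\notin I).$$
\item[(2)] $\|\Phi(z)-\Phi(z')\|_q\le\frac2c\|z-z'\|_2$ for all $z,z'\in\D^n$.
\item[(3)] If $z\in\D^n$, $u\in\T^k$ and $\|z-\alpha(u)\|_2\le c$, then $\|\Phi(z)-\beta(u)\|_q\le\frac14\|z-\alpha(u)\|_2$.
\end{enumerate}
\end{thm}

For each $q$ we fix such constants $N,c$, and call $(A,B,\Phi)$ a {\bf $q$-code of length $n$}. Note that the {\bf decoder} $\Phi$ turns a bound in the norm $\|\cdot\|_2$ into a bound in the stronger norm $\|\cdot\|_q$, with constants independent of $n$.

We use two facts about random matrices with independent mean zero entries.
\begin{itemize}
\item \cite[Theorem 1]{BGN} For $2\le q<\infty$ there is $K_q\ge1$ with this property. If $G$ is $n\times k$ with entries bounded by $1$, then the expected norm of $G:\ell^2_k\to\ell^q_n$, for the unnormalized norms, is at most $K_q\max(n^{1/q},k^{1/2})$.
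\item \cite[Theorem 4.6.1]{Ve} For each $R$ there is $C_R$ with this property. If $G$ is $l\times l'$ with entries of variance $1$ bounded by $R$, and $t\ge0$, then with probability at least $1-2e^{-t^2}$ every unit vector $\xi$ satisfies $\big||G\xi|-\sqrt l\big|\le C_R(\sqrt{l'}+t)$.
\end{itemize}

\begin{lem}\label{lem:random}
Let $2<q<4$. There are $N,K\ge1$ and $\tau>0$ such that for all large $n$, with $k,d$ as above, there are integer $n\times k$ matrices $A,B$ satisfying:
\begin{enumerate}
\item[(i)] $\frac N2|\xi|\le\|A\xi\|_2\le\|A\xi\|_q\le K|\xi|$ and $\|B\xi\|_q\le\frac N{16\pi}|\xi|$ for all $\xi\in\R^k$;
\item[(ii)] $\frac12\sqrt k\,|a|\le|\sum_ja_j\ga_j|\le N\sqrt k\,|a|$ for all $a\in\R^{2n}$ with at most $2d$ nonzero coordinates;
\item[(iii)] $\|\alpha(u)-\alpha(u')\|_2\ge\min(\tau,N\dist(u,u'))$ for all $u,u'\in\T^k$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix an integer $N\ge64\pi K_q$ and let $K=4N^2K_q$. Let the entries of $B$ be independent, with values $-1,0,1$ taken with probabilities $\frac14,\frac12,\frac14$. Let $A$ be the sum of $N^2$ further independent copies of $B$. The entries of $B$ and $A$ have variances $1/2$ and $N^2/2$ respectively.

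Since $k^{1/2}\le n^{1/q}$, the first fact and Markov's inequality show that both upper bounds in (i) hold with probability at least $1/2$. Since $k=o(n)$, the second fact with $t=\sqrt k$ gives the lower bound in (i) with probability tending to $1$.

For (ii), divide each $\ga_j$ by the standard deviation of its entries, and consider the $k\times2d$ matrices whose columns are $2d$ of these vectors. There are at most $(2n)^{2d}$ of them. Apply the second fact to each, with $t^2=4d\log(2n)=o(k)$. With probability tending to $1$, all their singular values lie between $\sqrt{k/2}$ and $\sqrt{2k}$. This gives (ii).

For (iii) it suffices to bound $F(u):=\|\alpha(u)-\alpha(0)\|_2$ from below. Represent $u$ by $\xi\in[-\frac12,\frac12]^k$, so that $\dist(u,0)=|\xi|$. Since $1\le q/2\le2$, we have $|e^{\im t}-1-\im t|\le2|t|^{q/2}$ for real $t$. So (i) implies
$$F(u)\ge\|2\pi A\xi\|_2-2\|2\pi A\xi\|_q^{q/2}\ge\pi N|\xi|-2(2\pi K|\xi|)^{q/2}.$$
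As $q>2$, there is $\tau\in(0,1/4]$, depending only on $q$, such that the right side is at least $N|\xi|$ whenever $N|\xi|\le\tau$.

Now let $u$ lie in $Z=\{u:N\dist(u,0)\ge\tau\}$. Then $F(u)^2$ is an average of $n$ independent variables with values in $[0,4]$, and its mean is
$$2-2\prod_{j=1}^k\cos^{2N^2}(\pi\xi_j)\ge2-2\exp(-\pi^2N^2|\xi|^2)\ge9\tau^2.$$
By Hoeffding's inequality, $F(u)<2\tau$ has probability at most $e^{-n\tau^4}$. The set $Z$ has a $\tau/(2\pi K)$-dense subset of size $e^{O(k\log k)}=e^{o(n)}$. With probability tending to $1$ we have $F\ge2\tau$ on this subset. When (i) holds, $F$ is $2\pi K$-Lipschitz, and then $F\ge\tau$ on $Z$. So for large $n$, (i)--(iii) hold together with positive probability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:code}]
Take $N,K,\tau,A,B$ from Lemma \ref{lem:random}. By (i), $A$ has rank $k$.

To prove (1), let $\mathcal R=\{a\in\R^{2n}:\sum_ja_j\ga_j=0\}$, and write $a_J$ for the restriction of $a$ to a set $J$. Given $a\in\mathcal R$, list the complement $I^c$ in order of decreasing $|a_j|$. Cut it into consecutive blocks $J_1,J_2,\dots$ of size $d$, the last possibly smaller. Then $|a_{J_{l+1}}|\le d^{-1/2}\sum_{j\in J_l}|a_j|$, so by (ii),
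$$\frac{\sqrt k}2|a_I|\le\Big|\sum_{j\in I\cup J_1}a_j\ga_j\Big|\le\sum_{l\ge2}\Big|\sum_{j\in J_l}a_j\ga_j\Big|\le\frac{N\sqrt k}{\sqrt d}\sum_{j\notin I}|a_j|.$$
Thus $a_{I^c}\mapsto-\langle b,a_I\rangle$, for $a\in\mathcal R$, is a well-defined linear functional of norm at most $2N|b|/\sqrt d$ on a subspace of $\ell^1(I^c)$. By the Hahn--Banach theorem it is given by numbers $(b_j)_{j\notin I}$ of absolute value at most $2N|b|/\sqrt d$. The full vector $(b_j)_{j\le2n}$ is orthogonal to $\mathcal R$, so it has the form $(\langle\ga_j,\xi\rangle)_{j\le2n}$. This proves (1).

We turn to the decoder. By (i),
\begin{equation}\label{eqn:beta}
\|\beta(u)-\beta(u')\|_q\le\tfrac N8\dist(u,u').
\end{equation}
For $z\in\D^n$ let $\Delta(z)=\min_u\|z-\alpha(u)\|_2$, and let $u_z\in\T^k$ attain the minimum.

\begin{claim}
There is $0<c<\min(1,\tau/5)$, depending only on $q$, such that if $\Delta(z),\Delta(z')\le2c$ and $\|z-z'\|_2\le c$, then $\|\beta(u_z)-\beta(u_{z'})\|_q\le\|z-z'\|_2$.
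\end{claim}

\begin{proof}[Proof of Claim]
We have $\|\alpha(u_z)-\alpha(u_{z'})\|_2\le5c<\tau$. By (iii), $u_{z'}=u_z+\xi$ for some $\xi\in\R^k$ with $N|\xi|\le5c$. Put $\zeta=2\pi A\xi$. By (i), $\|\zeta\|_2\ge\pi N|\xi|$ and $\|\zeta\|_q\le2K\|\zeta\|_2$. For $w\in\C^n$ and $t\in\R$ let
$$\varphi_w(t)=\frac1n\sum_{i=1}^n\operatorname{Re}\big(\overline{w_i}\,\alpha(u_z+t\xi)_i\big).$$
Since $\|w-\alpha(u_z+t\xi)\|_2^2=\|w\|_2^2+1-2\varphi_w(t)$, minimality gives $\varphi_z'(0)=\varphi_{z'}'(1)=0$.

Let $0\le t\le1$ and $y=z-\alpha(u_z+t\xi)$. Then $|y_i|\le2$ for all $i$, and $\|y\|_2\le(2+10\pi K)c$. The exponent $s=q/(q-2)$ exceeds $2$, so $\|y\|_s^s\le2^{s-2}\|y\|_2^2$. Choose $c$ so small that these bounds force $\|y\|_s\le1/(8K^2)$. By H\"older's inequality,
$$-\varphi_z''(t)\ge\frac1n\sum_{i=1}^n\zeta_i^2(1-|y_i|)\ge\|\zeta\|_2^2-\|\zeta\|_q^2\|y\|_s\ge\frac12\|\zeta\|_2^2.$$
Integrating over $[0,1]$, we obtain
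$$\tfrac12\|\zeta\|_2^2\le-\varphi_z'(1)=\varphi_{z'}'(1)-\varphi_z'(1)\le\|\zeta\|_2\|z-z'\|_2.$$
So $\pi N|\xi|\le2\|z-z'\|_2$, and the claim follows from \eqref{eqn:beta}.
\end{proof}

Let $\psi(z)=\min(1,\max(0,2-\Delta(z)/c))$, which is $(1/c)$-Lipschitz for $\|\cdot\|_2$, and define
$$\Phi(z)=\psi(z)\beta(u_z).$$
If $\|z-z'\|_2>c$, then (2) holds because its left side is at most $2$. If $\psi(z)$ or $\psi(z')$ vanishes, then the left side equals $|\psi(z)-\psi(z')|$ and (2) holds again. In the remaining case the claim bounds the left side by $(1+1/c)\|z-z'\|_2$. This proves (2).

In the situation of (3) we have $\psi(z)=1$ and $\|\alpha(u_z)-\alpha(u)\|_2\le2\|z-\alpha(u)\|_2<\tau$. By (iii), $N\dist(u_z,u)\le2\|z-\alpha(u)\|_2$. Now \eqref{eqn:beta} gives (3).
\end{proof}

\section{Summable solutions}\label{sec:solutions}

A $q$-code of length $n$ and a tuple $S\in\Ga^n$ determine the following equations for an unknown function $u:\Ga\to\R^k$:
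\begin{equation}\label{eqn:system}
(Au(x))_i=(Bu(s_i^{-1}x))_i\qquad(x\in\Ga,\ 1\le i\le n).
\end{equation}
In short, $Au=\sigma_SBu$. There are far more equations than unknowns at each point. Nevertheless:

\begin{thm}\label{thm:solution}
Let $\Ga$ be infinite, $2<q<r\le4$ and $0<\eps<2/q-2/r$. For all large $n$, every $q$-code of length $n$ and every $S\in\Ga^n$ with $\rho(S)\le n^{-1/2+\eps}$, the system \eqref{eqn:system} has a nonzero solution $u\in\ell^r(\Ga;\R^k)$.
\end{thm}

\begin{proof}
For $x\in\Ga$ and $1\le i\le n$ put $x^i=s_i^{-1}x$ and $x^{n+i}=s_ix$. Let $j\mapsto j^*$ be the involution of $\{1,\dots,2n\}$ exchanging $i$ and $n+i$. Then $(x^j)^{j^*}=x$, and \eqref{eqn:system} reads
\begin{equation}\label{eqn:edges}
\langle\ga_j,u(x)\rangle=\langle\ga_{j^*},u(x^j)\rangle\qquad(x\in\Ga,\ 1\le j\le2n).
\end{equation}

The operator $Qh(x)=\sum_{j=1}^{2n}h(x^j)$ has norm at most $2n$ on $\ell^1(\Ga)$ and at most $2n^{1/2+\eps}$ on $\ell^2(\Ga)$. By the Riesz--Thorin theorem its norm on $\ell^{r/2}(\Ga)$ is at most $2n^{2/r+\eps}$. For large $n$ this is less than $R:=d/(4N^2)$. Choose a strictly positive $h_0\in\ell^{r/2}(\Ga)$ and put $h=\sum_{l\ge0}R^{-l}Q^lh_0$. Then
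$$h\in\ell^{r/2}(\Ga),\qquad h>0,\qquad Qh\le Rh.$$
Enumerate $\Ga$ so that $h$ is nonincreasing. Let $I(x)$ be the set of $j$ such that $x^j$ equals or precedes $x$. Then $|I(x)|h(x)\le Qh(x)$, so $|I(x)|\le R\le d$.

We define $u(x)$ by induction along the enumeration, so that \eqref{eqn:edges} holds for $j\in I(x)$ and
\begin{equation}\label{eqn:induction}
\langle\ga_j,u(x)\rangle^2\le h(x)\qquad\text{for }j\notin I(x).
\end{equation}
Note that if $x^j=x$ then both $j$ and $j^*$ belong to $I(x)$. At the first point $x$, let $u(x)$ be a nonzero vector orthogonal to $\{\ga_j:j\in I(x)\}$ and small enough for \eqref{eqn:induction}. This is possible because $d<k$.

At a later point $x$, define $b\in\R^{I(x)}$ by $b_j=0$ if $x^j=x$, and $b_j=\langle\ga_{j^*},u(x^j)\rangle$ otherwise. In the second case $j^*\notin I(x^j)$, so $b_j^2\le h(x^j)$. Hence $|b|^2\le Qh(x)\le Rh(x)$. Let $u(x)$ be the vector provided by Theorem \ref{thm:code}(1). Then \eqref{eqn:edges} holds for $j\in I(x)$, and \eqref{eqn:induction} holds because $4N^2|b|^2/d\le h(x)$.

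Each equation in \eqref{eqn:edges} is enforced at the later of the points $x,x^j$, so $u$ is a nonzero solution. Also $|Au(x)|^2\le(R+2n)h(x)$ for every $x$. Since $A$ has rank $k$, it follows that $u\in\ell^r(\Ga;\R^k)$.
\end{proof}

\section{A Poincar\'e inequality}\label{sec:poincare}

We now show that for $p<q$, every approximate torus-valued solution of the same equations on the dual of an $\ell^p$-module is nearly constant.

\begin{thm}\label{thm:poincare}
Let $2<p<q<4$. There are $\rho_0,C>0$ with the following property. Let $\Ga$ be nonamenable, $(A,B,\Phi)$ a $q$-code of length $n$, and $S\in\Ga^n$ a tuple with $\rho(S)\le\rho_0$. Then for every $\ell^p$-module $M$ and every measurable $U:X_M\to\T^k$,
\begin{equation}\label{eqn:poincare}
\Big\|\beta\circ U-\int\beta\circ U\,d\mu\Big\|_{2,2}\le C\,\big\|\alpha\circ U-\sigma_S(\beta\circ U)\big\|_{2,2}.
\end{equation}
\end{thm}

The proof needs two estimates for $\sigma_S$. The first will control gradients and the second will control errors.

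\begin{lem}\label{lem:spread}
Let $2<p<q<\infty$. There is $\kappa>0$, depending only on $p$ and $q$, with the following property. If $\Ga\cc\Omega$ preserves a $\sigma$-finite measure, $S\in\Ga^n$, and $P_S$ has norm at most $\rho$ on $L^2(\Omega)$, then
$$\|\sigma_S\xi\|_{p,2}\le\rho^\kappa\|\xi\|_{p,q}\qquad\text{for all measurable }\xi:\Omega\to\C^n.$$
\end{lem}

\begin{proof}
Let $h(\omega)=\|\xi(\omega)\|_q$ and $b=2(q-p)/(q-2)$. Then $0<b<2$, so $t:=p/b$ lies in $(1,\infty)$. Put $G_i=|\xi_i|^qh^{p-q}$, with $G_i=0$ where $h=0$, and $G=\frac1n\sum_is_iG_i$. Then $\int G=\int h^p$.

We have $|\xi_i|^2=G_i^{2/q}(h^b)^{1-2/q}$. So H\"older's inequality in the index $i$ gives the pointwise bound $\|\sigma_S\xi\|_2^2\le G^{2/q}(P_S(h^b))^{1-2/q}$. Raise this to the power $p/2$ and apply H\"older's inequality on $\Omega$:
$$\|\sigma_S\xi\|_{p,2}^p\le\Big(\int G\Big)^{p/q}\Big(\int(P_S(h^b))^t\Big)^{1-p/q}\le\|P_S\|_{L^t\to L^t}^{t(1-p/q)}\int h^p.$$
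Since $P_S$ is a contraction on $L^1$ and $L^\infty$, the Riesz--Thorin theorem bounds its norm on $L^t$ by $\rho^{2\min(1/t,1-1/t)}$.
\end{proof}

\begin{lem}\label{lem:small}
Let $q>2$ and $c>0$. There is $0<\eps_0\le1$, depending only on $q$ and $c$, with the following property. Let $\Ga\cc(X,\mu)$ be pmp and $S\in\Ga^n$, and suppose $P_S$ has norm at most $\eps_0$ on $L^2_0(X)$. If $\xi:X\to\C^n$ has coordinates bounded by $2$ and $\eps:=\|\xi\|_{2,q}\le\eps_0$, then
$$\mu\{x:\|\sigma_S\xi(x)\|_2>c/2\}\le\eps^2/64.$$
\end{lem}

\begin{proof}
Choose $\theta>0$ with $(4/c)^q\theta^{q-2}\le1/128$. The set $Y=\{x:\|\xi(x)\|_q>\theta\}$ has measure at most $\eps^2/\theta^2$. Write $\xi=\xi'+\xi''$ with $\xi''=1_Y\xi$. We have
$$\|\sigma_S\xi'\|_{q,2}^q\le\|\sigma_S\xi'\|_{q,q}^q=\|\xi'\|_{q,q}^q\le\theta^{q-2}\eps^2,$$
so $\mu\{\|\sigma_S\xi'\|_2>c/4\}\le\eps^2/128$ by Markov's inequality.

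Next, $\|\sigma_S\xi''\|_2^2\le4P_S1_Y$ pointwise, and $\int(P_S1_Y)^2\,d\mu\le\mu(Y)^2+\eps_0^2\mu(Y)$. Therefore
$$\mu\{\|\sigma_S\xi''\|_2>c/4\}\le\mu\{P_S1_Y>c^2/64\}\le(8/c)^4(\theta^{-4}+\theta^{-2})\eps_0^2\,\eps^2.$$
This is at most $\eps^2/128$ if $\eps_0$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poincare}]
Take $c$ from Theorem \ref{thm:code}, $\kappa$ from Lemma \ref{lem:spread} and $\eps_0$ from Lemma \ref{lem:small}. Choose $0<\rho_0\le\eps_0$ with $(2/c)\rho_0^\kappa\le1/2$, and let $C=10/(c\eps_0)$. By Proposition \ref{prop:koopman}, $P_S$ has norm at most $\rho_0$ on $L^2_0(X_M)$. Put
$$f=\beta\circ U,\qquad\eta=\|\alpha\circ U-\sigma_Sf\|_{2,2}.$$
The left side of \eqref{eqn:poincare} is at most $1$, so we may assume $10\eta/c<\eps_0$. Fix any $\eps_1$ with $10\eta/c<\eps_1\le\eps_0$. It suffices to show that $\|f-\int f\,d\mu\|_{2,2}\le\eps_1$.

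For measurable $\phi:X_M\to\D^n$ define $\mathcal T\phi=\Phi\circ(\sigma_S\phi)$, which again takes values in $\D^n$.

\begin{claim}\label{claim:error}
If $\|\phi-f\|_{2,q}\le\eps_1$ then $\|\mathcal T\phi-f\|_{2,q}\le\eps_1$.
\end{claim}

\begin{proof}[Proof of Claim]
Let $E_1(x)=\|\sigma_S(\phi-f)(x)\|_2$ and $E_2(x)=\|\sigma_Sf(x)-\alpha(U(x))\|_2$. Their $L^2$-norms are at most $\eps_1$ and $\eta$ respectively. Theorem \ref{thm:code}(3) applies wherever both are at most $c/2$, and $\|\mathcal T\phi-f\|_q\le2$ everywhere. So pointwise
$$\|\mathcal T\phi-f\|_q\le\tfrac14(E_1+E_2)+2\cdot1_{\{E_1>c/2\}}+2\cdot1_{\{E_2>c/2\}}.$$
By Lemma \ref{lem:small}, $\mu\{E_1>c/2\}\le\eps_1^2/64$. By Markov's inequality, $\mu\{E_2>c/2\}\le4\eta^2/c^2$. Taking $L^2$-norms gives
\[
\|\mathcal T\phi-f\|_{2,q}\le\frac{\eps_1+\eta}4+\frac{\eps_1}4+\frac{4\eta}c\le\frac{\eps_1}2+\frac{5\eta}c\le\eps_1.\qedhere
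\]
\end{proof}

\begin{claim}\label{claim:gradient}
If $\phi:X_M\to\D^n$ is a cylinder function then so is $\mathcal T\phi$, and $\|\nabla\mathcal T\phi\|_{p,q}\le\frac12\|\nabla\phi\|_{p,q}$.
\end{claim}

\begin{proof}[Proof of Claim]
The first assertion holds because $\Phi$ is Lipschitz. Applying Theorem \ref{thm:code}(2) to difference quotients and using Lemma \ref{lem:gradient}(2), we get
$$\|\nabla\mathcal T\phi\|_q\le\tfrac2c\|\nabla\sigma_S\phi\|_2=\tfrac2c\|\sigma_S\nabla\phi\|_2$$
almost everywhere on $X_M\times\Ga$. Now apply Lemma \ref{lem:spread} with $\Omega=X_M\times\Ga$.
\end{proof}

Approximate $f$ by a trigonometric polynomial, and compose each coordinate with the nearest point retraction $\C\to\D$. This gives a cylinder function $\phi_0:X_M\to\D^n$ with $\|\phi_0-f\|_{2,q}\le\eps_1$. By Lemma \ref{lem:gradient}(1), $\|\nabla\phi_0\|_{p,q}$ is finite. Let $\phi_j=\mathcal T^j\phi_0$. By Claims \ref{claim:error} and \ref{claim:gradient},
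$$\|\phi_j-f\|_{2,2}\le\eps_1\text{ for all }j,\qquad\|\nabla\phi_j\|_{p,q}\to0.$$
Lemma \ref{lem:gradient}(3) shows that $\widehat{\phi_j}(m)\to0$ for every nonzero $m\in M$. By Parseval's identity and Fatou's lemma,
\[
\Big\|f-\int f\,d\mu\Big\|_{2,2}^2=\sum_{m\ne0}\|\widehat f(m)\|_2^2\le\liminf_{j\to\infty}\sum_{m\ne0}\|\widehat f(m)-\widehat{\phi_j}(m)\|_2^2\le\eps_1^2.\qedhere
\]
\end{proof}

\section{Continuum many extreme points}

We can now prove the main result.

\begin{thm}\label{thm:main}
Let $\Ga$ be a countable nonamenable group. There are $\ell^p$-modules $M_p$, $2\le p\le4$, increasing with $p$ and with $M_2=\Z\Ga$, such that the actions $\bfa_p=\bfa(M_p)$ have the following properties.
\begin{enumerate}
\item[(1)] Each $\bfa_p$ is essentially free, mixing and strongly ergodic, and its Koopman representation on $L^2_0$ is isomorphic to $\lambda^{\oplus\infty}$.
\item[(2)] If $p<r$ then $\bfa_p$ is a factor of $\bfa_r$, while $\bfa_r$ is neither weakly contained nor stably weakly contained in $\bfa_p$.
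\end{enumerate}
\end{thm}

\begin{lem}\label{lem:separate}
Let $\Ga$ be nonamenable and $2<p<r\le4$. There is a finite set $F_{p,r}\subseteq\ell^r(\Ga;\R)$ such that $\bfa(M')\not\prec\bfa(M)$ whenever $M$ is an $\ell^p$-module and $M'$ is an $\ell^4$-module containing $F_{p,r}$.
\end{lem}

\begin{proof}
Fix $q\in(p,r)$ and $0<\eps<2/q-2/r$, and note that $\eps<1/2$. By Theorem \ref{thm:ramanujan} we can choose $S\in\Ga^n$ with $\rho(S)\le n^{-1/2+\eps}$, where $n$ is so large that Theorems \ref{thm:code}, \ref{thm:solution} and \ref{thm:poincare} all apply. Fix a $q$-code of length $n$ and a nonzero solution $u=(u_1,\dots,u_k)\in\ell^r(\Ga;\R^k)$ of \eqref{eqn:system}. Let $F_{p,r}=\{u_1,\dots,u_k\}$.

Define $U:X_{M'}\to\T^k$ by $U(x)=(x(u_1),\dots,x(u_k))$. The $i$-th coordinates of $\alpha\circ U$ and $\beta\circ U$ are the characters $\chi_{(Au)_i}$ and $\chi_{(Bu)_i}$. By \eqref{eqn:system}, $\alpha\circ U=\sigma_S(\beta\circ U)$. Since $A$ has rank $k$, some $(Au)_i$ is nonzero, and then so is $(Bu)_i$. Thus for this $U$ the right side of \eqref{eqn:poincare} is $0$ and the left side is at least $n^{-1/2}$.

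So \eqref{eqn:poincare} also fails for some measurable $U':X_{M'}\to\T^k$ which is uniformly close to $U$ and takes finitely many values. Let $\{P_j\}$ be the partition into its level sets. With the values held fixed, both sides of \eqref{eqn:poincare} are continuous functions of the numbers $\mu(gP_j\cap P_{j'})$ for $g\in\{1,s_1,\dots,s_n\}$. If $\bfa(M')\prec\bfa(M)$, then assigning the same values to a suitable partition of $X_M$ gives a map $X_M\to\T^k$ for which \eqref{eqn:poincare} fails. This contradicts Theorem \ref{thm:poincare}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $M_p$ be the group generated by $\Z\Ga$ and all translates of the sets $F_{p',r'}$, where $p',r'$ are rational and $2<p'<r'\le p$. These groups increase with $p$, each $M_p$ is an $\ell^p$-module, and $M_2=\Z\Ga$. Part (1) is Proposition \ref{prop:koopman}.

Let $p<r$. Restriction from $M_r$ to $M_p$ is a factor map from $\bfa_r$ onto $\bfa_p$. Choose rationals with $p<p'<r'<r$. Then $M_p$ is an $\ell^{p'}$-module and $F_{p',r'}\subseteq M_r$, so $\bfa_r\not\prec\bfa_p$ by Lemma \ref{lem:separate}.

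Finally, suppose $\bfa_r\prec_s\bfa_p$, so that $\bfa_r\prec\bfa_p\times\bfi$. An ergodic action which is weakly contained in an action $\bfb$ is weakly contained in almost every ergodic component of $\bfb$ \cite[Theorem 3.12]{TD}. The ergodic components of $\bfa_p\times\bfi$ are copies of $\bfa_p$. Hence $\bfa_r\prec\bfa_p$, which we have just excluded.
\end{proof}

\begin{cor}\label{cor:dichotomy}
Let $\Ga$ be a countable group. If $\Ga$ is amenable then $\FSW_\Ga$ is a point. Otherwise $\FSW_\Ga$ has continuum many extreme points, and it contains an affinely homeomorphic copy of $\Prob(\Ca)$.
\end{cor}

\begin{proof}
The amenable case is contained in \cite[Theorem 1.8]{TD}. In the nonamenable case the classes $SW(\bfa_p)$ are distinct extreme points. The extreme points of a metrizable simplex form a $G_\delta$ set. Being uncountable, this set contains a Cantor set $Z$. The barycenter map on $\Prob(Z)$ is continuous and affine, and it is injective because representing measures are unique.
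\end{proof}

\begin{remark}\label{rem:hayes}
A point $x\in X_M$ is a $p$-summable homoclinic point if $g\mapsto\dist(x(gm),0)$ lies in $\ell^p(\Ga)$ for every $m\in M$. For an $\ell^p$-module the points $y_{v,t}$ have this property. They separate the elements of $M$, so they generate a dense subgroup of $X_M$. Thus for every nonamenable group and every $p>2$ there is an algebraic action with dense $p$-summable homoclinic group which is not weakly contained in the Bernoulli shift $\bfa_2$. By \cite{Ha} this cannot happen for $p=2$.
\end{remark}

\begin{remark}
The actions $\bfa_p$ form a chain. We do not know whether every nonamenable group also has an uncountable antichain of free ergodic classes, or whether the $\ell^p$-modules continue to produce new classes at every $p>4$.
\end{remark}

\section{Product groups}

We end with a negative answer to \cite[Problem 10.32]{BK}. Note that the nonamenable group $\Lambda\times\Delta$ below fails to have property (T) as soon as $\Delta$ does.

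\begin{thm}\label{thm:products}
Let $\Lambda$ be an infinite group with property (T) and let $\Delta$ be a countable group. Then $\FSW_{\Lambda\times\Delta}$ is not the Poulsen simplex. If $\Delta=F_2$, it is not a Bauer simplex either.
\end{thm}

\begin{lem}\label{lem:restriction}
Let $\Ga=\Ga_1\times\Ga_2$. Restriction of actions defines a continuous affine surjection $\FSW_\Ga\to\FSW_{\Ga_1}$, which maps the extreme points onto the extreme points.
\end{lem}

\begin{proof}
Let $\bfa=\Ga\cc(X,\mu)$. The $\Ga$-equivariant maps $X\to\Ca^\Ga$ and the $\Ga_1$-equivariant maps $X\to\Ca^{\Ga_1}$ both correspond to measurable maps $X\to\Ca$. So the projection $\Ca^\Ga\to\Ca^{\Ga_1}$ pushes $\Factor(\bfa)$ onto $\Factor(\bfa|_{\Ga_1})$. Applying this to $\bfa\times\bfi$ and using compactness, we see that it pushes $SW(\bfa)$ onto $SW(\bfa|_{\Ga_1})$. Hence restriction is well defined, continuous and affine.

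If $\bfb_1,\bfb_2$ are free ergodic actions of $\Ga_1,\Ga_2$, then the coordinatewise action of $\Ga$ on the product space is free and ergodic. Its restriction to $\Ga_1$ is stably weakly equivalent to $\bfb_1$. So every extreme point of $\FSW_{\Ga_1}$ is the image of an extreme point, and the map is onto by the Krein--Milman theorem.

Finally let $\bfa$ be ergodic, and let $x\mapsto\mu_x$ be the ergodic decomposition of $\bfa|_{\Ga_1}$. Each $g\in\Ga_2$ commutes with $\Ga_1$, so for almost every $x$ it is an isomorphism from $\Ga_1\cc(X,\mu_x)$ to $\Ga_1\cc(X,\mu_{gx})$. Thus $x\mapsto SW(\Ga_1\cc(X,\mu_x))$ is $\Ga$-invariant, and hence almost surely constant. Its distribution is the representing measure of $SW(\bfa|_{\Ga_1})$, which is therefore an extreme point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:products}]
Suppose the extreme points of $\FSW_{\Lambda\times\Delta}$ are dense. By Lemma \ref{lem:restriction}, so are those of $\FSW_\Lambda$. They also form a closed set, by \cite[Theorem 11.1]{BTD}. So every point of $\FSW_\Lambda$ is extreme, and $\FSW_\Lambda$ is a single point. Since $\Lambda$ is nonamenable, this contradicts Corollary \ref{cor:dichotomy}.

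Suppose $\FSW_{\Lambda\times F_2}$ is a Bauer simplex. By Lemma \ref{lem:restriction}, the extreme points of $\FSW_{F_2}$ then form a compact set. This is impossible, since $\FSW_{F_2}$ is the Poulsen simplex \cite[Corollary 1.1]{Bu}.
\end{proof}

\end{document}
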